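\documentclass[12pt,leqno]{amsbook}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{chapter}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{covering}[equation]{Covering Lemma}
\newtheorem{problem}[equation]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\mass}{\operatorname{mass}}
\newcommand{\dens}{\operatorname{dens}}

\begin{document}
\frontmatter
\title{Maximal Averages Along Families of Lipschitz Vector Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the maximal function over short line segments whose direction
at $x$ is any one of $v_1(x),\dots,v_N(x)$, where the $v_i$ are arbitrary
Lipschitz unit vector fields in the plane. We prove that its norm from
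$L^2$ to weak $L^2$ is $O(\sqrt{\log N})$, which is sharp. This was known
for constant fields, by a theorem of Katz. For an infinite lacunary family
of Lipschitz fields we prove that the norm is finite. Both results follow
from one covering lemma, which also applies to real and complex
hyperplanes and to curves.
\end{abstract}

\maketitle

\chapter*{Preface}

Averages over line segments of arbitrary direction satisfy no maximal
inequality, because of the Besicovitch set. There are two classical ways
to restrict the segments. One can fix a small set of directions and allow
each point to choose freely among them. Or one can allow all directions,
and prescribe a single one at each point in a Lipschitz manner. The first
restriction leads to the theorems on lacunary and on finite sets of
directions. The second leads to Zygmund's conjecture, which has recently
been proved.

We ask what happens when both freedoms are present. Each point chooses
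freely from a small set of directions, and this set moves in a Lipschitz
manner. Its members may approach one another, cross and separate.
Estimates for the individual fields do not say how the segments of
different fields overlap. The arguments for fixed directions rely on a
fixed partition of the circle, which is no longer available.

We show that, on weak $L^2$, the motion costs nothing. A family of $N$
Lipschitz fields obeys the same bound as $N$ fixed directions, and a
lacunary family of Lipschitz fields is bounded. The proof is geometric.
Its only analytic input is the Hardy--Littlewood maximal theorem.

Chapter 1 contains the statements, and Chapter 2 the examples. The
covering lemma is proved in Chapter 3 and applied in Chapter 4.

\mainmatter

\chapter{Overview of the Main Results}

Let $\mathcal V=(v_i)_{i\in I}$ be a countable family of maps from $\R^2$
to the unit circle, each with Lipschitz constant at most $L>0$. Define
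\[
 M_{\mathcal V,\epsilon}f(x)=\sup_{i\in I}\ \sup_{0<r\le\epsilon}\
 \frac1{2r}\int_{-r}^{r}|f(x+\tau v_i(x))|\,d\tau .
\]
We take $f$ to be Borel. The estimates below show that the operator is
well defined on $L^2$.

Two extreme cases are understood. If $\mathcal V$ consists of $N$ constant
fields, Katz \cite{Katz} proved that the norm from $L^2$ to $L^{2,\infty}$
is $O(\sqrt{\log N})$. If $\mathcal V$ consists of one Lipschitz field, a
bound for $\epsilon\simeq1/L$ is Zygmund's conjecture, proved by Long
\cite{Long}. Summing Long's estimate over $N$ fields gives $O(\sqrt N)$,
and we know of no better earlier bound.

\begin{problem}
What is the order of growth in $N$ of the weak $L^2$ norm of
$M_{\mathcal V,\epsilon}$, for $N$ Lipschitz fields and
$\epsilon\simeq1/L$? Is this norm finite for a lacunary sequence of
Lipschitz fields?
\end{problem}

We answer both questions.

\begin{theorem}\label{t.N}
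There are absolute constants $c,C>0$ such that, for any $N$ fields and
$\epsilon=c/L$,
\[
 \|M_{\mathcal V,\epsilon}f\|_{2,\infty}\le C\sqrt{\log(1+N)}\,\|f\|_2 .
\]
The dependence on $N$ is best possible.
\end{theorem}

\begin{theorem}\label{t.lac}
Let $v,v_1,v_2,\dots$ have Lipschitz constants at most $L$. Suppose that,
for some $0<\sigma<1$,
\[
 |v_{k+1}(x)-v(x)|\le\sigma|v_k(x)-v(x)|,\qquad k\ge1,\ x\in\R^2 .
\]
Then $M_{\mathcal V,c/L}$ is of weak type $(2,2)$, with a bound depending
only on $\sigma$. For $f\in L^2_{\rm loc}$ and almost every $x$,
\[
 \lim_{r\to0}\ \sup_k\frac1{2r}\int_{-r}^r|f(x+\tau v_k(x))-f(x)|\,d\tau=0 .
\]
\end{theorem}

For example, $v_k(x)$ may be the rotation of $v(x)$ through the angle
$2^{-k}$. The two theorems are instances of one estimate, for the
following class of families.

\begin{definition}\label{d.DN}
Let $(\mathbb D,\rho)$ be a separable metric space. A countable family
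$(v_i)_{i\in I}$ of Borel maps into $\mathbb D$ is a
\emph{$(D,N)$-family} if there are sets
$\emptyset=I_0\subset I_1\subset\dots\subset I_D=I$ with this property.
For every point $x$, every $\theta\in\mathbb D$ and every $1\le r\le D$,
at most $N$ indices $i\in I_r$ satisfy
\[
 \rho(\theta,v_i(x))<\tfrac12\inf_{k\in I_{r-1}}\rho(\theta,v_k(x)).
\]
The infimum over the empty set is $\infty$. Throughout, we write
\[
 \Theta=D\log(1+DN).
\]
\end{definition}

Any $N$ maps form a $(1,N)$-family. On the circle, $\rho$ is the
Euclidean distance.

\begin{theorem}\label{t.DN}
If $\mathcal V$ is a $(D,N)$-family of unit vector fields with Lipschitz
constants at most $L$, then
\[
 |\{M_{\mathcal V,c/L}f>\lambda\}|\le C\,\Theta\,\lambda^{-2}\|f\|_2^2,
 \qquad\lambda>0 .
\]
\end{theorem}

Interpolation with $L^\infty$ gives the bound $C_p\Theta^{1/p}$ on $L^p$
for $2<p<\infty$.

The proof uses neither the order of the circle nor the straightness of
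the segments. We record one extension of each kind. Call a set $\Sigma$
of linear maps from $\R^d$ to $\R^m$ \emph{elliptic} if there is a
constant $\Lambda_0$ with
\[
 \|U-U'\|\,|\xi|\le\Lambda_0|(U-U')^*\xi|,\qquad U,U'\in\Sigma,\ \xi\in\R^m .
\]
The real linear functionals on $\R^d$ form an elliptic set, and so do the
complex linear functionals on $\mathbb C^{n-1}$. Their graphs are real and
complex hyperplanes.

\begin{theorem}\label{t.planes}
Let $\Sigma$ be elliptic. Let $U_i:\R^d\times\R^m\to\Sigma$ be a
$(D,N)$-family with $\|U_i(s,z)-U_i(s,z')\|\le L|z-z'|$. Then
\[
 f\longmapsto\sup_i\sup_{0<r\le c/L}r^{-d}
 \int_{|t|<r}|f(s+t,z+U_i(s,z)t)|\,dt
\]
has norm at most $C\sqrt\Theta$ from $L^2$ to $L^{2,\infty}$. Here $c$
and $C$ depend only on $d$, $m$ and $\Lambda_0$.
\end{theorem}

\begin{theorem}\label{t.curves}
Let $F(t,y,p)$ be continuous on $\R^3$, and $L_0$-Lipschitz in each of $y$
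and $p$. Let $u_1,\dots,u_N$ be real Borel functions on $\R^2$ that are
$L_0$-Lipschitz in the second variable. For $x=(s,z)$ let $\gamma^i_x$
solve
\[
 \ddot\gamma=F(t,\gamma,\dot\gamma),\qquad
 \gamma(s)=z,\quad\dot\gamma(s)=u_i(x).
\]
There is $\epsilon=\epsilon(L_0)>0$ such that
\[
 f\longmapsto\max_i\sup_{0<r\le\epsilon}\frac1{2r}
 \int_{s-r}^{s+r}|f(t,\gamma_x^i(t))|\,dt
\]
has norm at most $C\sqrt{\log(1+N)}$ from $L^2$ to $L^{2,\infty}$.
\end{theorem}

Fixed lacunary directions were treated geometrically by Str\"omberg
\cite{Str1} and by C\'ordoba and R.~Fefferman \cite{CF}. The range $p>1$
is due to Nagel, Stein and Wainger \cite{NSW}, and higher orders of
lacunarity to Sj\"ogren and Sj\"olin \cite{SS}. Katz's theorem was
preceded by Str\"omberg's for equally spaced directions \cite{Str2}. It
was reproved by Alfonseca, Soria and Vargas \cite{ASV}, and extended to
hyperplanes by Di Plinio and Parissis \cite{DP1}. The survey \cite{DP2}
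describes this theory.

For a single field, Bourgain \cite{Bourgain} settled the real analytic
case. Lacey and Li \cite{LL} proved a weak $L^2$ bound for rectangles on
which a Lipschitz field often points along the long side. Stein's
conjecture on the corresponding Hilbert transform is proved in \cite{OAI}.
Long \cite{Long} obtains the strong $L^2$ maximal inequality in the plane,
and differentiation along hyperplane fields. A maximal inequality for a
single field of complex or quaternionic hyperplanes is in \cite{Disks}. We
claim no novelty for one field. The new assertions are the logarithmic
dependence on $N$ and the bounds for infinite families. We do not use any
of the results for a single field.

We do use the method of Lacey and Li \cite[Chapter 3]{LL}, which builds on
\cite{CF} and on Str\"omberg's work. They expand an $L^2$ norm into pairs
of rectangles, and charge some pairs to the shorter rectangle and the
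others to the longer one. Along the longer rectangle, the Lipschitz
condition lets them pay for each crossing with the set where the field
points in the direction of that crossing. Our estimate \eqref{e.uni3}
adapts this argument. We have no density hypothesis, so there remain pairs
that cannot be paid for in this way. The main new step, Lemma
\ref{l.count}, shows that they occur at few angles. The logarithm then
comes from the method of Stein and N.~J.~Weiss \cite{SW} for adding weak
type estimates.

\chapter{Connections to Kakeya's Maximal Function and Lacunary Directions}

\section*{Lacunary Sequences}

The fields of Theorem \ref{t.lac}, together with $v$, form a
$(2,N)$-family with $N$ depending only on $\sigma$. Let $I_1$ consist of
the index of $v$. If $|\theta-v_k(x)|<\frac12|\theta-v(x)|$, then
\[
 \tfrac12|\theta-v(x)|<|v_k(x)-v(x)|<\tfrac32|\theta-v(x)| .
\]
This holds for at most $1+\log3/\log(1/\sigma)$ values of $k$. So the
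maximal inequality in Theorem \ref{t.lac} follows from Theorem \ref{t.DN}.
The limit in Theorem \ref{t.lac} is zero for continuous $f$, and the usual
density argument gives the general case.

\section*{The Logarithm is Sharp}

We recall the standard example; see \cite[\S2]{DP2}. Take as constant
fields the $n$-th roots of unity, with $n$ large. Any $L>0$ is admissible,
so we may take $\epsilon=2$. Let
$f(x)=|x|^{-1}\one_{\{1/n\le|x|\le1\}}$, so that $\|f\|_2^2=2\pi\log n$.
Through each point of the unit disc there is a line, in one of these
directions, that passes within $\pi/n$ of the origin. Hence
$M_{\mathcal V,2}f\gtrsim\log n$ on the unit disc, and the weak $L^2$ norm
is $\gtrsim\sqrt{\log n}$. Together with the case $D=1$ of Theorem
\ref{t.DN}, this proves Theorem \ref{t.N}.

If $N\ge5$ and $n=N^D$, the same directions form a $(D,N)$-family, with
$I_r$ the $N^r$-th roots of unity. Thus Theorem \ref{t.DN} is sharp in
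both parameters when $N\ge\max(5,D)$.

\chapter{The Maximal Function Over Transversal Graphs}

\section*{The Weak Type Estimate}

Fix a half-open cube $Q^0\subset\R^d$, and put $X=Q^0\times\R^m$. In this
chapter all cubes are dyadic subcubes of $Q^0$. We write $\ell(P)$ for the
diameter of $P$, and $\ell_0=\ell(Q^0)$. Points of $X$ are written
$x=(s,z)$ and $x'=(s',z')$.

Let $v_i:X\to\mathbb D$ be a $(D,N)$-family such that
\begin{equation}\label{e.lip}
 \rho(v_i(s,z),v_i(s,z'))\le L|z-z'| .
\end{equation}
For each $i$ let $X_i\subset X$ be a Borel set. For $x\in X_i$ let
$\gamma_x^i:Q^0\to\R^m$ be continuous, with $\gamma_x^i(s)=z$, and let
$\gamma_x^i(t)$ be jointly Borel in $(x,t)$. We regard $v_i(x)$ as the
direction of the graph of $\gamma^i_x$.

We assume that there is $\Lambda\ge1$ with the following two properties.
Let $h=\gamma^i_x-\gamma^{i'}_{x'}$ and
$\varrho=\rho(v_i(x),v_{i'}(x'))$. Then
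\begin{gather}
 |h(t)|\le\Lambda\bigl(|h(t')|+\varrho|t-t'|\bigr),\qquad t,t'\in Q^0,
 \label{e.grow}\\
 |\{t\in P:|h(t)|\le w\}|\le
 \Lambda\Bigl(\frac{w}{\varrho\,\ell(P)}\Bigr)^m|P| .
 \label{e.trans}
\end{gather}
The second is required for all cubes $P$ and all $w>0$, whenever
$\varrho>0$. Implied constants depend only on $d$, $m$ and $\Lambda$.
Define
\[
 \mathbf Mf(x)=\sup_{i\,:\,x\in X_i}\ \sup_{Q\ni s}\
 \frac1{|Q|}\int_Q|f(t,\gamma_x^i(t))|\,dt ,
\]
an empty supremum being zero.

\begin{theorem}\label{t.graphs}
If $6L\Lambda\ell_0\le1$, then
$|\{\mathbf Mf>\lambda\}|\lesssim\Theta\lambda^{-2}\|f\|_{L^2(X)}^2$.
\end{theorem}

\subsection*{Reduction to a Covering Lemma}

Let $E\subset X$ be a bounded Borel set. Suppose that each $x\in E$ is
assigned, in a Borel manner, an index $i(x)$ with $x\in X_{i(x)}$ and a
cube $Q_x\ni s$. Suppose that only finitely many cubes occur. Write
\[
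 \gamma_x=\gamma_x^{i(x)},\qquad\theta_x=v_{i(x)}(x),\qquad
 \rho(x,x')=\rho(\theta_x,\theta_{x'}).
\]
Fix $w>0$, and set
\[
 T_x=\{(t,y):t\in Q_x,\ |y-\gamma_x(t)|\le w\},\qquad
 \varphi_x=|T_x|^{-1}\one_{T_x}.
\]

\begin{covering}\label{l.cover}
There is a set $E'\subset E$ such that $|E'|\ge\frac12|E|$ and
\[
 \Bigl\|\int_{E'}\varphi_x\,dx\Bigr\|_2^2\lesssim\Theta|E| .
\]
\end{covering}

We first deduce Theorem \ref{t.graphs}. Let $f\ge0$ be uniformly
continuous. By monotone convergence we may restrict the supremum to
finitely many indices and cubes, and estimate a bounded part $E$ of the
level set. Choose $i(x)$ and $Q_x$ so that the average exceeds $\lambda$.
For small $w$ we have $\int f\varphi_x>\lambda/2$ for all $x\in E$.
Therefore
\[
 \tfrac14\lambda|E|\le\int_X f\int_{E'}\varphi_x\,dx
 \lesssim\|f\|_2\,(\Theta|E|)^{1/2},
\]
which is the desired estimate. Monotone convergence extends it to lower
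semicontinuous $f\ge0$. For Borel $f$, the function $|f|$ has lower
semicontinuous majorants with norm arbitrarily close to $\|f\|_2$. This
gives the theorem.

It remains to prove the Covering Lemma. All sets and functions below are
Borel, because $I$ is countable and $\mathbb D$ is separable.

\subsection*{Maximal Functions on the Cross Sections}

Put $K(x,x')=\int\varphi_x\varphi_{x'}$. We call $(x,x')\in E\times E$ a
\emph{pair} if $Q_{x'}\subset Q_x$ and $K(x,x')>0$. Cubes that intersect
are nested, so
\begin{equation}\label{e.expand}
 \Bigl\|\int_{E'}\varphi_x\,dx\Bigr\|_2^2
 \le2\iint_{\text{pairs in }E'\times E'}K(x,x')\,dx\,dx' .
\end{equation}
For a cube $P$ define
\[
 k_P(x,x')=\frac{|\{t\in P:|\gamma_x(t)-\gamma_{x'}(t)|\le2w\}|}{w^m|P|}.
\]
For a pair we have
\begin{equation}\label{e.Kk}
 K(x,x')\lesssim|Q_x|^{-1}k_{Q_{x'}}(x,x').
\end{equation}

\begin{lemma}\label{l.two}
Let $R=w+\rho(x,x')\ell(P)$. Then $k_P(x,x')\lesssim R^{-m}$. If
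$k_P(x,x')\ne0$, then $|\gamma_x-\gamma_{x'}|\le2\Lambda R$ on $P$.
\end{lemma}

\begin{proof}
The first claim is trivial if $\rho(x,x')\ell(P)\le w$, and otherwise
follows from \eqref{e.trans}. The second follows from \eqref{e.grow}.
\end{proof}

Let $\mathcal X=\{(x,t):x\in E,\ t\in Q_x\}$. To a set
$\mathcal A\subset\mathcal X$ we attach measures on $\R^m$, a mass, and a
maximal function:
\begin{gather*}
 \nu_t^{\mathcal A}(Y)=\int_E\one_{\mathcal A}(x,t)\,
 \one_Y(\gamma_x(t))\,\frac{dx}{|Q_x|},\qquad
 \mass\mathcal A=\iint_{\mathcal A}\frac{dt\,dx}{|Q_x|},\\
 \mathcal M\mathcal A(x')=\sup_{R>0}R^{-m}\nu_{s'}^{\mathcal A}(B(z',R)).
\end{gather*}
Thus $\mass\mathcal X=|E|$. The Hardy--Littlewood inequality for measures,
applied for each $s'$, gives
\begin{equation}\label{e.HL}
 |\{\mathcal M\mathcal A>\lambda\}|\lesssim\lambda^{-1}\mass\mathcal A .
\end{equation}

A pair is \emph{parallel} if $\rho(x,x')\ell_0\le w$. Every other pair has
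a \emph{class}, the integer $j$ with $2^j\le\rho(x,x')<2^{j+1}$.

\begin{lemma}\label{l.one}
Fix $x'\in E$, $\mathcal A\subset\mathcal X$ and $j\in\mathbb Z$. Let $G$
be the set of $x$ such that $(x,x')$ is a pair of class $j$ and
$(x,s')\in\mathcal A$. Then
\[
 \int_GK(x,x')\,dx\lesssim\mathcal M\mathcal A(x').
\]
The same holds with parallel pairs in place of pairs of class $j$.
\end{lemma}

\begin{proof}
Put $R=w+2^j\ell(Q_{x'})$, or $R=w$ in the parallel case. By \eqref{e.Kk}
and Lemma \ref{l.two}, each $x\in G$ satisfies
$K(x,x')\lesssim|Q_x|^{-1}R^{-m}$ and $|\gamma_x(s')-z'|\le4\Lambda R$.
\end{proof}

For a countable collection $(\mathcal A_k)$ of subsets of $\mathcal X$,
let $\mathcal M_n(\mathcal A_k)_k(x')$ be the supremum of the sums of at
most $n$ of the numbers $\mathcal M\mathcal A_k(x')$. The next lemma is a
form of the argument in \cite{SW}.

\begin{lemma}\label{l.SW}
For $n\ge1$ and $\lambda>0$,
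\[
 |\{\mathcal M_n(\mathcal A_k)_k>\lambda\}|
 \lesssim\lambda^{-1}\log(1+n)\sum_k\mass\mathcal A_k .
\]
\end{lemma}

\begin{proof}
Write $g_k=\mathcal M\mathcal A_k$. The union of the sets
$\{g_k>\lambda\}$ is controlled by \eqref{e.HL}. Terms with
$g_k\le\lambda/2n$ contribute at most $\lambda/2$ to a sum of $n$ terms.
So on the rest of the level set,
\[
 \sum_kg_k\one_{\{\lambda/2n<g_k\le\lambda\}}>\lambda/2 .
\]
By \eqref{e.HL}, the $k$-th summand has integral
$\lesssim\log(1+n)\mass\mathcal A_k$. Apply Chebyshev's inequality.
\end{proof}

\subsection*{The Fields Seen From One Graph}

For $x\in E$ and $t\in Q^0$, define
\[
 a_x^i(t)=\rho\bigl(\theta_x,v_i(t,\gamma_x(t))\bigr),\qquad
 b_x^r(t)=\inf_{i\in I_r}a_x^i(t),\qquad b_x=b_x^D .
\]
Call an index $i$ \emph{visible} at $(x,t)$ if $i\in I_r$ and
$a_x^i(t)<\frac12b_x^{r-1}(t)$ for some $r$. By Definition \ref{d.DN}, at
most $DN$ indices are visible at $(x,t)$.

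If $b_x^r(t)<\frac12b_x^{r-1}(t)$, the same definition shows that the
infimum $b_x^r(t)$ is attained. In that case let $i_r(x,t)$ be the first
index of $I_r$ that attains it, in a fixed enumeration of $I$.

The Lipschitz condition enters only through the next lemma.

\begin{lemma}\label{l.angles}
If $(x,x')$ is a pair of class $j$, then for all $i\in I$ and $t\in Q^0$,
\[
 |a_x^i(t)-a_{x'}^i(t)|\le2^{j+2},\qquad a_x^i(t)+a_{x'}^i(t)\ge2^{j-1}.
\]
In particular, $b_x(s')\le2^{j+2}$.
\end{lemma}

\begin{proof}
Let $\varrho=\rho(x,x')$, so that $w<\varrho\ell_0$. The two graphs come
within $2w$ of each other. By \eqref{e.grow},
$|\gamma_x-\gamma_{x'}|\le3\Lambda\varrho\ell_0$ on $Q^0$. By
\eqref{e.lip}, the values of $v_i$ at $(t,\gamma_x(t))$ and
$(t,\gamma_{x'}(t))$ are then at distance at most $\varrho/2$. The two
inequalities follow from the triangle inequality. For the last claim, note
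that $a_{x'}^{i(x')}(s')=0$.
\end{proof}

We use three sequences of subsets of $Q_x$:
\begin{align*}
 \mathsf B_{x,j}&=\{t\in Q_x:b_x(t)\le2^{j+6}\},\\
 \mathsf A_{x,j}&=\{t\in Q_x:2^{j-2}\le b_x^r(t)\le2^{j+6}
   \text{ for some }1\le r\le D\},\\
 \mathsf C_{x,j}&=\{t\in Q_x:2^{j-3}\le a_x^i(t)\le2^{j+4}
   \text{ for some $i$ visible at }(x,t)\}.
\end{align*}
They satisfy $\mathsf A_{x,j}\subset\mathsf B_{x,j}$, and
\begin{equation}\label{e.overlap}
 \sum_j\one_{\mathsf A_{x,j}}\le9D,\qquad
 \sum_j\one_{\mathsf C_{x,j}}\le8DN .
\end{equation}

On $\mathsf B_{x,j}\setminus\mathsf A_{x,j}$, some field is much closer to
$\theta_x$ than $2^j$. That field can stand in for $\theta_x$ when the
angle is measured from the other graph.

\begin{lemma}\label{l.proxy}
Let $(x,x')$ be a pair of class $j$, and let
$t\in\mathsf B_{x,j}\setminus\mathsf A_{x,j}$. There is an $r$ such that
$i=i_r(x,t)$ is defined and
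\[
 2^{j-2}\le a_{x'}^i(t)\le2^{j+3},\qquad b_{x'}^{r-1}(t)\ge2^{j+5}.
\]
In particular, $i$ is visible at $(x',t)$.
\end{lemma}

\begin{proof}
Let $r$ be least with $b_x^r(t)\le2^{j+6}$. Then
$b_x^{r-1}(t)>2^{j+6}$. Since $t\notin\mathsf A_{x,j}$, we have
$b_x^r(t)<2^{j-2}$. So $i=i_r(x,t)$ is defined, and $a_x^i(t)<2^{j-2}$.
Now apply Lemma \ref{l.angles}.
\end{proof}

\subsection*{Construction of $E'$}

Write $\dens_PS=|S\cap P|/|P|$. From now on $\delta$ ranges over
$1,\frac12,\frac14,\dots$, and $H$ over $1,2,4,\dots$. For $t\in Q_x$ put
\[
 \pi_x(t)=\dens_{Q_x}\{t':b_x(t')\le b_x(t)\}.
\]
The set $\{\pi_x\le\tau\}$ is an increasing union of sublevel sets of
$b_x$, each of density at most $\tau$. Hence
\begin{equation}\label{e.quantile}
 \dens_{Q_x}\{\pi_x\le\tau\}\le\tau,\qquad0\le\tau\le1 .
\end{equation}

Let $n_x^\delta(t)$ be the number of integers $k$ for which there is a
cube $P$ with $t\in P\subset Q_x$ and
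$\dens_P\mathsf C_{x,k}>\delta/4$. By the dyadic maximal inequality and
\eqref{e.overlap}, the average of $n_x^\delta$ over $Q_x$ is at most
$32DN/\delta$. Define
\[
 W_x(t)=\frac1{\pi_x(t)}+\frac1{DN}\sum_\delta\delta^2n_x^\delta(t).
\]
Then $W_x\ge1$. The second term has average at most $64$, so
\eqref{e.quantile} gives
\begin{equation}\label{e.W}
 \dens_{Q_x}\{W_x>H/2\}\lesssim H^{-1}.
\end{equation}

Consider the following subsets of $\mathcal X$:
\begin{align*}
 \mathcal L_\delta&=\{(x,t):\pi_x(t)\le\delta\},\\
 \mathcal N_i&=\{(x,t):i=i_r(x,t)\text{ for some }r\},\\
 \mathcal W_{H,j}&=\{(x,t):t\in\mathsf A_{x,j},\ H/2<W_x(t)\le H\}.
\end{align*}
By \eqref{e.overlap}, \eqref{e.quantile} and \eqref{e.W},
\[
 \mass\mathcal L_\delta\le\delta|E|,\qquad
 \sum_i\mass\mathcal N_i\le D|E|,\qquad
 \sum_j\mass\mathcal W_{H,j}\lesssim\frac DH|E| .
\]
Let $E'$ be the set of $x'\in E$ such that, for all $\delta$ and $H$,
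\begin{align}
 \mathcal M\mathcal L_\delta(x')&\le\kappa\,\delta^{1/2},\label{e.E1}\\
 \mathcal M_{DN}(\mathcal N_i)_i(x')&\le\kappa\,\Theta,\label{e.E2}\\
 \mathcal M_{11DNH^4}(\mathcal W_{H,j})_j(x')&\le\kappa\,H^{-1/2}\Theta .
 \label{e.E3}
\end{align}
From \eqref{e.HL} and Lemma \ref{l.SW},
\[
 |E\setminus E'|\lesssim\frac{|E|}\kappa
 \Bigl(\sum_\delta\delta^{1/2}+1+\sum_HH^{-1/2}\log(2H)\Bigr).
\]
We fix $\kappa$, depending only on $m$, so that $|E'|\ge\frac12|E|$.

\subsection*{Three Uniform Estimates}

The set of $(x,x')$ with $s'\in Q_x$ and $W_x(s')=\infty$ is null, by
\eqref{e.W}. We disregard it.

Let $(x,x')$ be a pair of class $j$. A cube $P$ is \emph{intermediate} for
this pair if $Q_{x'}\subset P\subset Q_x$. Lemma \ref{l.angles} gives
$s'\in\mathsf B_{x,j}$, and so
$\dens_{Q_x}\mathsf B_{x,j}\ge\pi_x(s')>0$. We may therefore define the
\emph{level} of the pair to be the $\delta$ for which
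\[
 \delta/2<\max_{P\text{ intermediate}}\dens_P\mathsf B_{x,j}\le\delta .
\]
It satisfies
\begin{equation}\label{e.level}
 \delta\ge\dens_{Q_x}\mathsf B_{x,j}\ge\pi_x(s')\ge1/W_x(s').
\end{equation}
Each pair of class $j$ and level $\delta$ is of one of three kinds.
\begin{itemize}
\item It is \emph{separated} if $s'\notin\mathsf A_{x,j}$.
\item It is \emph{unpopular} if $s'\in\mathsf A_{x,j}$, and
$\dens_P\mathsf A_{x,j}<\delta/4$ for every intermediate $P$.
\item It is \emph{popular} if $s'\in\mathsf A_{x,j}$, and
$\dens_P\mathsf A_{x,j}\ge\delta/4$ for some intermediate $P$.
\end{itemize}
Popular pairs are charged to $x$, and all others to $x'$. We claim that
\begin{align}
 \int_{\{x\,:\,(x,x')\text{ parallel or separated}\}}K(x,x')\,dx
   &\lesssim\Theta,\qquad x'\in E',\label{e.uni1}\\
 \int_{\{x\,:\,(x,x')\text{ unpopular}\}}K(x,x')\,dx
   &\lesssim\Theta,\qquad x'\in E',\label{e.uni2}\\
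 \int_{\{x'\in E'\,:\,(x,x')\text{ popular}\}}K(x,x')\,dx'
   &\lesssim D,\qquad x\in E.\label{e.uni3}
\end{align}
Integrate each estimate in its free variable and use \eqref{e.expand}.
This gives the Covering Lemma.

\subsection*{The Proof of \eqref{e.uni1}}

Since $\mathcal L_1=\mathcal X$, Lemma \ref{l.one} and \eqref{e.E1} show
that the parallel pairs contribute $O(1)$.

Let $(x,x')$ be a separated pair of class $j$. Apply Lemma \ref{l.proxy}
with $t=s'$. It gives an index $i$, visible at $(x',s')$, with
\[
 (x,s')\in\mathcal N_i,\qquad2^{j-2}\le a_{x'}^i(s')\le2^{j+3}.
\]
For given $x'$ and $i$, the inequalities allow at most six values of $j$.
By Lemma \ref{l.one}, the separated pairs contribute at most a constant
times
\[
 \sum_{i\text{ visible at }(x',s')}\mathcal M\mathcal N_i(x').
\]
This sum has at most $DN$ terms, so \eqref{e.E2} bounds it by
$\kappa\Theta$.

\subsection*{The Proof of \eqref{e.uni2}}

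There is no bound on the number of classes of unpopular pairs with a given
$x'$. There is one once the size of $W_x(s')$ is restricted.

\begin{lemma}\label{l.count}
Fix $x'$ and $H$. The unpopular pairs $(x,x')$ with $W_x(s')\le H$ belong
to at most $11DNH^4$ classes.
\end{lemma}

\begin{proof}
Let $(x,x')$ and $(\tilde x,x')$ be unpopular pairs of the same level
$\delta$, with classes $j$ and $k\ge j+10$. We show that $k$ is one of the
integers counted by $n_x^\delta(s')$.

Choose cubes $P_1$ and $P_2$, intermediate for the first and the second
pair respectively, with
\[
 \dens_{P_1}\mathsf B_{x,j}>\delta/2,\qquad
 \dens_{P_2}\mathsf B_{\tilde x,k}>\delta/2 .
\]
Both contain $Q_{x'}$. The smaller of them, $P$, is intermediate for both
pairs. Applying Lemma \ref{l.angles} to each pair, we get
\[
 b_{\tilde x}\le b_x+2^{j+2}+2^{k+2}.
\]
Hence $\mathsf B_{x,j}\cap P\subset\mathsf B_{\tilde x,k}$. So
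$\dens_P\mathsf B_{\tilde x,k}>\delta/2$, whether $P=P_1$ or $P=P_2$.
Since $(\tilde x,x')$ is unpopular,
\begin{equation}\label{e.BA}
 \dens_P(\mathsf B_{\tilde x,k}\setminus\mathsf A_{\tilde x,k})>\delta/4 .
\end{equation}

Let $t\in P\cap\mathsf B_{\tilde x,k}\setminus\mathsf A_{\tilde x,k}$.
Lemma \ref{l.proxy}, applied to $(\tilde x,x')$, gives $r$ and $i\in I_r$
with
\[
 2^{k-2}\le a_{x'}^i(t)\le2^{k+3},\qquad b_{x'}^{r-1}(t)\ge2^{k+5}.
\]
Now apply Lemma \ref{l.angles} to $(x,x')$. Since $2^{j+2}\le2^{k-8}$, we
obtain
\[
 2^{k-3}\le a_x^i(t)\le2^{k+3}+2^{k-8},\qquad
 b_x^{r-1}(t)\ge2^{k+5}-2^{k-8}.
\]
Thus $i$ is visible at $(x,t)$, and $t\in\mathsf C_{x,k}$. By
\eqref{e.BA}, $\dens_P\mathsf C_{x,k}>\delta/4$. As $s'\in P\subset Q_x$,
the integer $k$ is counted by $n_x^\delta(s')$.

Now impose $W_x(s')\le H$. By \eqref{e.level}, only levels $\delta\ge1/H$
occur, and there are at most $H$ of them. For these levels,
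\[
 n_x^\delta(s')\le DN\delta^{-2}W_x(s')\le DNH^3 .
\]
Take any finite set of classes that occur at level $\delta$, and let
$(x,x')$ realize the smallest. By the first part of the proof, the set has
at most $10+DNH^3$ elements. Summing over the levels proves the lemma.
\end{proof}

Let $(x,x')$ be an unpopular pair of class $j$, with
$H/2<W_x(s')\le H$. Then $(x,s')\in\mathcal W_{H,j}$. By Lemmas
\ref{l.one} and \ref{l.count}, and by \eqref{e.E3}, the left side of
\eqref{e.uni2} is at most a constant times
\[
 \sum_H\mathcal M_{11DNH^4}(\mathcal W_{H,j})_j(x')
 \le\kappa\,\Theta\sum_HH^{-1/2}\lesssim\Theta .
\]

\subsection*{The Proof of \eqref{e.uni3}}

Fix $x$, $j$ and $\delta$. Let $G$ be the set of $x'\in E'$ for which
$(x,x')$ is a popular pair of class $j$ and level $\delta$. Put
$\Omega=\bigcup_{x'\in G}Q_{x'}$.

\begin{lemma}\label{l.cross}
We have
$\displaystyle\int_GK(x,x')\,dx'\lesssim\delta^{1/2}|\Omega|/|Q_x|$.
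\end{lemma}

\begin{proof}
Define
\[
 g(t)=\int_G\frac{\one_{Q_{x''}}(t)}{w^m|Q_{x''}|}\,
 \one_{\{|\gamma_x(t)-\gamma_{x''}(t)|\le2w\}}\,dx'' .
\]
By \eqref{e.Kk}, it suffices to prove that
$\int g\lesssim\delta^{1/2}|\Omega|$. For a cube $P$, let $g_P$ be the
same integral restricted to those $x''$ with $Q_{x''}\supset P$. We first
prove that
\begin{equation}\label{e.local}
 \int_Pg_P\lesssim\delta^{1/2}|P|\qquad
 \text{if }P\supset Q_{x'}\text{ for some }x'\in G .
\end{equation}

Fix such an $x'$, and let $x''\in G$ satisfy $Q_{x''}\supset P$. Then
$s'\in Q_{x''}$. By Lemma \ref{l.angles}, $b_x(s')\le2^{j+2}$, and hence
$b_{x''}(s')\le2^{j+3}$. The same lemma gives
\[
 \{t\in Q_{x''}:b_{x''}(t)\le2^{j+3}\}\subset\mathsf B_{x,j}.
\]
The pair $(x,x'')$ has level $\delta$, so
$\dens_{Q_{x''}}\mathsf B_{x,j}\le\delta$. Therefore
$\pi_{x''}(s')\le\delta$. In other words,
$(x'',s')\in\mathcal L_\delta$.

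Let $R=w+2^j\ell(P)$. By Lemma \ref{l.two}, $k_P(x,x'')\lesssim R^{-m}$.
If $k_P(x,x'')\ne0$, that lemma also gives
\[
 |\gamma_{x''}(s')-z'|
 \le|\gamma_{x''}(s')-\gamma_x(s')|+|\gamma_x(s')-\gamma_{x'}(s')|
 \le8\Lambda R .
\]
Consequently
\[
 \frac1{|P|}\int_Pg_P
 =\int_{\{x''\in G\,:\,Q_{x''}\supset P\}}k_P(x,x'')\,\frac{dx''}{|Q_{x''}|}
 \lesssim\mathcal M\mathcal L_\delta(x').
\]
Since $x'\in E'$, \eqref{e.E1} yields \eqref{e.local}.

Let $\mathcal T$ be the finite collection of cubes $P$ such that
$Q_{x'}\subset P\subset Q_{x''}$ for some $x',x''\in G$. For
$P\in\mathcal T$, let $F_P$ be the set of $t$ for which $P$ is the
smallest member of $\mathcal T$ containing $t$. The sets $F_P$ partition
$\Omega$. Every $Q_{x''}$ with $x''\in G$ belongs to $\mathcal T$, so
$g=g_P$ on $F_P$.

A child of $P$ that contains a member of $\mathcal T$ is itself in
$\mathcal T$. So $F_P$ is a union of children of $P$, and
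$|P|\le2^d|F_P|$ unless $F_P$ is empty. By \eqref{e.local},
\[
 \int g\le\sum_{F_P\ne\emptyset}\int_Pg_P
 \lesssim\delta^{1/2}\sum_{P\in\mathcal T}|F_P|=\delta^{1/2}|\Omega| .
 \qedhere
\]
\end{proof}

Put $\alpha_j=\dens_{Q_x}\mathsf A_{x,j}$ and
$\beta_j=\dens_{Q_x}\mathsf B_{x,j}$. By the definition of a popular pair,
$\Omega$ is covered by cubes $P\subset Q_x$ with
$\dens_P\mathsf A_{x,j}\ge\delta/4$. Hence
$|\Omega|\le4\delta^{-1}\alpha_j|Q_x|$, and Lemma \ref{l.cross} gives
\[
 \int_GK(x,x')\,dx'\lesssim\delta^{-1/2}\alpha_j .
\]
By \eqref{e.level}, only $\beta_j>0$ and $\delta\ge\beta_j$ occur. Summing
over $\delta$ and $j$, we bound the left side of \eqref{e.uni3} by a
constant times $\sum_{\beta_j>0}\alpha_j\beta_j^{-1/2}$.

If $t\in\mathsf A_{x,j}$, then $t\in\mathsf B_{x,j}$, and so
$\pi_x(t)\le\beta_j$. By \eqref{e.overlap} and \eqref{e.quantile},
\[
 \sum_{\beta_j>0}\alpha_j\beta_j^{-1/2}
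 \le\frac{9D}{|Q_x|}\int_{Q_x}\pi_x(t)^{-1/2}\,dt
 \le9D\int_0^1\tau^{-1/2}\,d\tau=18D .
\]
This proves \eqref{e.uni3}. The Covering Lemma and Theorem \ref{t.graphs}
follow.

\chapter{Applications to Lines, Planes and Curves}

There are $3^d$ dyadic grids in $\R^d$ such that each ball of radius $r$
lies in a cube of side at most $12r$ from one of them. So a maximal
function over balls of radius at most $\epsilon$ in the variable $t$ is
dominated by a constant times the sum of $3^d$ dyadic maximal functions,
over cubes of side at most $12\epsilon$. In each grid, the largest such
cubes $Q^0$ give disjoint slabs $Q^0\times\R^m$, and the estimates of
Theorem \ref{t.graphs} add over these slabs. In each application it is
thus enough to verify \eqref{e.lip}, \eqref{e.grow} and \eqref{e.trans},
and to take $\epsilon$ so small that $6L\Lambda\ell_0\le1$.

\section*{Vector Fields in the Plane}

We prove Theorem \ref{t.DN}. Divide the circle into four arcs of length
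$\pi/2$, and split the supremum according to the arc containing $v_i(x)$.
After a rotation of the plane, we need only treat the arc
$\{e^{\mathrm i\alpha}:|\alpha|\le\pi/4\}$.

Let $\mathbb D$ be the whole circle, and let $X_i$ be the set where $v_i$
takes values in this arc. If $v_i(x)=e^{\mathrm i\alpha}$ lies in the arc,
put $\gamma_x^i(t)=z+(t-s)\tan\alpha$. The average over a segment centered
at $x$ is then the average of $|f(t,\gamma_x^i(t))|$ over an interval
centered at $s$. On the arc,
\[
 |e^{\mathrm i\alpha}-e^{\mathrm i\alpha'}|\le|\tan\alpha-\tan\alpha'|
 \le2|e^{\mathrm i\alpha}-e^{\mathrm i\alpha'}| .
\]
So \eqref{e.grow} and \eqref{e.trans} hold with $d=m=1$ and $\Lambda=2$.
Condition \eqref{e.lip} is part of the hypothesis. This proves Theorem
\ref{t.DN}, and by Chapter 2 also Theorems \ref{t.N} and \ref{t.lac}.

\section*{Elliptic Families of Planes}

We prove Theorem \ref{t.planes}. Take $\mathbb D=\Sigma$ with the operator
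norm, $v_i=U_i$, $X_i=X$, and $\gamma_x^i(t)=z+U_i(x)(t-s)$. The
difference $h$ of two such maps is affine, and its linear part $V$ has
norm $\varrho$. This gives \eqref{e.grow}.

If $\varrho>0$, ellipticity says that $V$ has rank $m$, and that its
nonzero singular values are at least $\varrho/\Lambda_0$. So the
projection of $\{t\in P:|h(t)|\le w\}$ onto $(\ker V)^\perp$ lies in a
ball of radius $\Lambda_0w/\varrho$. Its projection onto $\ker V$ has
diameter at most $\ell(P)$. The set therefore has measure
$\lesssim(w/\varrho)^m\ell(P)^{d-m}$, which is \eqref{e.trans}.

\section*{Solutions of a Second Order Equation}

We prove Theorem \ref{t.curves}. Let $t_0$ be the left endpoint of $Q^0$.
Take $\mathbb D=\R^2$, $X_i=X$, and
$v_i(x)=(\gamma_x^i(t_0),\dot\gamma_x^i(t_0))$.

Let $h$ be the difference of two solutions, and let
$\varrho=|(h,\dot h)(t_0)|$. Then $|\ddot h|\le L_0(|h|+|\dot h|)$. If
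$\ell_0\le1$ is small in terms of $L_0$, Gronwall's inequality gives
\[
 \varrho/2\le|(h,\dot h)(t)|\le2\varrho,\qquad
 |\dot h(t)-\dot h(t')|\le\varrho/8,\qquad t,t'\in Q^0 .
\]
The first pair of inequalities yields \eqref{e.lip} with $L=2(1+L_0)$, and
\eqref{e.grow} with $\Lambda=2$.

We check \eqref{e.trans} with $\Lambda=16$. It is trivial if
$w\ge\varrho/4$. If $|h(t)|\le w<\varrho/4$ at some point, then
$|\dot h(t)|\ge\varrho/4$ there. Hence $|\dot h|\ge\varrho/8$ throughout
$Q^0$, and $\{|h|\le w\}$ has measure at most $16w/\varrho$. This proves
the theorem.

\section*{Limits of the Method}

The Covering Lemma is an $L^2$ statement. It gives no estimate for $p<2$,
and no strong type estimate at $p=2$. For $N<D$ we do not know whether the
factor $\log D$ in $\Theta$ is needed. Finally, \eqref{e.trans} fails for
intersecting lines in $\R^3$, so our results do not cover line fields in
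three or more dimensions.

\backmatter
\end{document}
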